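\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\ad{ad}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
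\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\ofrak}{\mathfrak{o}}
\newcommand{\cfrak}{\mathfrak{c}}
\newcommand{\ifrak}{\mathfrak{i}}
\newcommand{\rhobar}{\overline{\rho}}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{theo0}{Theorem}[section]

\title{The Cohen--Macaulay property for generic tamely potentially crystalline deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the potentially crystalline deformation rings of an unramified extension of $\Q_p$, with Hodge--Tate weights $(n-1,\dots,1,0)$ and a sufficiently generic tame inertial type, are Cohen--Macaulay for every $n$ and every residual representation. For $n\geq 4$ this was known only for special residual representations. We realize the local model of Le, Le Hung, Levin and Morra as a component of a scheme of flags fixed by an endomorphism, and resolve it by Cohen--Macaulay sheaves obtained by wall-crossing. It follows that the corresponding global deformation rings have no $p$-torsion when they are finite.
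\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, an integer $n\geq 2$ and a finite unramified extension $K$ of $\Q_p$. This paper concerns the singularities of the rings which parametrize the potentially crystalline lifts of an $n$-dimensional mod $p$ representation of the absolute Galois group $G_K$. Kisin (\cite{Kisin}) defined these rings as flat closures of their generic fibres, which he showed to be regular. The definition provides no equations, and in particular no control of the depth. Yet the depth matters: when the local rings are Cohen--Macaulay, the Taylor--Wiles--Kisin method also controls the $p$-torsion of global deformation rings (\cite{Snowden}, \cite{HP}). We prove that they are Cohen--Macaulay, in every dimension, in minimal regular weight and for generic tame types.

To state the results, let $\F$ be a sufficiently large finite field of characteristic $p$, let $\Ocal:=W(\F)$ and $\eta:=(n-1,\dots,1,0)$. For a continuous $\rhobar:G_K\to\GL_n(\F)$ and a tame inertial type $\tau$, let $R^{\eta,\tau}_{\rhobar}$ be the framed potentially crystalline deformation ring of type $\tau$ and of Hodge--Tate weights $\eta$ at every embedding of $K$. We use the conventions and the notion of genericity of \cite{LLLM}. Thus, for $P\in\Z[X_1,\dots,X_n]$, we call $\tau$ \emph{$P$-generic} if it has a lowest alcove presentation $(s_j,\mu_j)_j\in(S_n\times\Z^n)^{[K:\Q_p]}$ with $P(\mu_j)\not\equiv0 \bmod p$ for all $j$. For fixed $P\neq0$ and $[K:\Q_p]$, the proportion of $P$-generic types tends to $1$ as $p$ grows.

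\begin{theo0}[Theorem \ref{galois}]\label{1}
There is a nonzero $P\in\Z[X_1,\dots,X_n]$, depending only on $n$, such that for every $P$-generic tame type $\tau$ and every $\rhobar$ the ring $R^{\eta,\tau}_{\rhobar}$ is zero or Cohen--Macaulay.
\end{theo0}

Note that $\rhobar$ may be wildly ramified. As in \cite{LLLM}, the polynomial $P$ is not explicit. The global consequence is Corollary \ref{global}.

For $n=2$ and $n=3$ Theorem \ref{1} follows from explicit presentations, with explicit genericity (\cite{EGS}, \cite{shapes}, \cite{wild}). For general $n$ such presentations are available when $\rhobar$ is in certain nearly extremal positions relative to $\tau$ (\cite{extremal}, \cite{colength}). To our knowledge the theorem was open for every $n\geq4$. Some genericity is necessary, already for $n=2$ (\cite{LMM}). In other directions, the Cohen--Macaulay property is proven in \cite{HP} and \cite{Bao} for many two-dimensional deformation rings of $G_{\Q_p}$ of higher weight, and in \cite{BLL} for a partial resolution of the crystalline stack of weight $(2,1,0)$ over ramified fields.

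The proof has a Galois-theoretic input and a geometric part. The input is the theorem of Le, Le Hung, Levin and Morra (\cite{LLLM}) that the singularities of $R^{\eta,\tau}_{\rhobar}$ are those of a product of projective $\Ocal$-schemes $M(\eta,\nabla_{\bf a})$, ${\bf a}\in\Ocal^n$. These are degenerations of the flag variety, again defined as flat closures. The models of {\it loc.cit.} have in general non-reduced special fibres and are not normal, so the methods which apply to Schubert varieties are not available.

\begin{theo0}[Theorem \ref{mixed}]\label{2}
There is a nonzero $P_1\in\Z[X_1,\dots,X_n]$ such that $M(\eta,\nabla_{\bf a})$ is Cohen--Macaulay whenever $P_1({\bf a})\in\Ocal^\times$.
\end{theo0}

By spreading out it suffices to treat the analogue $M$ of $M(\eta,\nabla_{\bf a})$ over $\C[t]_{(t)}$. A point of $M$ is a lattice $\Lambda$ stable under a differential operator $\xi$, together with a $\xi$-stable flag in $\Lambda/v\Lambda$. Let $S$ be the image of $M$ when the flag is forgotten, and let $\Ycal\to S$ be the scheme of \emph{all} $\xi$-stable flags. Locally on $S$ we have $\Ycal=S\times_{\mathfrak g}\widetilde{\mathfrak g}$, where $\widetilde{\mathfrak g}\to\mathfrak g=\mathfrak{gl}_n$ is Grothendieck's simultaneous resolution, and $M$ is one of the $n!$ irreducible components of $\Ycal$.

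\begin{theo0}[Theorem \ref{main}]\label{3}
The scheme $\Ycal$ is reduced and Gorenstein, and every reduced union of irreducible components of $\Ycal$ is Cohen--Macaulay.
\end{theo0}

The technique of viewing a space of Galois representations as one component of a fibre product with $\widetilde{\mathfrak g}$ is due to Breuil, Hellmann and Schraen (\cite{BHS}). In their case the fibre product is $\widetilde{\mathfrak g}\times_{\mathfrak g}\widetilde{\mathfrak g}$, whose components are Cohen--Macaulay by Bezrukavnikov--Riche (\cite{BR}). That theorem does not apply here, since $S$ is singular and carries no stable flag. We argue in three steps.

First, we deduce from Haiman's theorem on the isospectral Hilbert scheme (\cite{Haiman}) that the special fibre of $S$ is integral, normal and Cohen--Macaulay (\S\ref{geometry}).

Second, we start from a line bundle on $\Ycal$ and apply the wall-crossing functors $\Theta_s=\pi_s^*\pi_{s*}$, which are affine versions of the functors of \cite{BR}. We show that all the resulting sheaves are Cohen--Macaulay, and that on forgetting the flag they become direct sums of explicit line bundles on translates of $S$. The main ingredient is a vanishing theorem on Bott--Samelson varieties (\S\ref{sheaves}). It rests on Saito's Hodge modules, whose link with the kernels of \cite{BR} for finite Weyl groups is used in \cite{DV}.

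Third, we show that a complex of such sheaves is exact as soon as it becomes exact after applying boundedly many $\Theta_s$ and forgetting the flag (Proposition \ref{detect}). With this criterion we build a resolution of a line bundle on $M$ whose dual is again exact, which proves Theorem \ref{3}. The sheaves we use behave like the projective modules of a Frobenius kernel, in line with the dictionary established for cycles by Feng and Le Hung (\cite{FL}), but the proofs do not use this analogy.

\medskip
\noindent{\bf Notation:} We set $G:=\GL_n$ and $N:=n(n-1)/2$. We write $B$ and $T$ for the upper triangular and the diagonal subgroups, and $\Ocal(-\rho)$ for the square root of the canonical bundle of $G/B$. A bar denotes reduction modulo $t$. A coherent sheaf on an ind-projective scheme is a coherent sheaf on one of its projective closed subschemes. The functors $f^*$ and $f_*$ are not derived. We write $D^{\leq i}$ (resp.\ $D^{\geq i}$) for the complexes with cohomology in degrees $\leq i$ (resp.\ $\geq i$).

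\section{The geometry of some schemes of lattices}\label{geometry}

We introduce the schemes $S$, $\Ycal$ and $M$, and we determine the special fibre of $S$.

\subsection{Preliminaries}\label{prelim}

We define ind-schemes of chains of lattices and describe the relevant part of their generic fibres.

Until the end of \S\ref{model} we work over $A:=\C[t]_{(t)}$. We fix $a=(a_1,\dots,a_n)\in\C^n$ with entries algebraically independent over $\Q$, viewed as a diagonal matrix. Let $v$ be a variable and set:
$$z:=v-t,\qquad \xi:=z(v\partial_v+a).$$
For a noetherian $A$-algebra $R$, a \emph{lattice} is an $R[v]$-module $\Lambda$ such that, for some $m$, we have $(vz)^mR[v]^n\subseteq\Lambda\subseteq(vz)^{-m}R[v]^n$ and $(vz)^{-m}R[v]^n/\Lambda$ is locally free over $R$. Its \emph{colength} is the rank of this quotient minus $2mn$.

Let $J\subseteq\Z$ be nonempty with $J+n=J$. Let $\Fl_J$ be the ind-projective $A$-scheme of decreasing chains of lattices $(\Lambda_j)_{j\in J}$, where $\Lambda_j$ has colength $N+j$ and $\Lambda_{j+n}=v\Lambda_j$. The operator $\xi$ preserves all the $(vz)^mR[v]^n$ and lies over a derivation of $R[v]$ preserving the ideal $(v)$. It therefore defines a vector field on $\Fl_J$. Its zero scheme $Z_J$ classifies the chains with $\xi\Lambda_j\subseteq\Lambda_j$ for all $j$. We omit $J$ when $J=\Z$.

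The projection $q_J:\Fl\to\Fl_J$ is a Zariski-locally trivial fibration in products of flag varieties, and $Z$ is the zero scheme in $q_J^{-1}(Z_J)$ of a section of the relative tangent bundle. Let $\pi_J:Z\to Z_J$ be the induced map. We write $\pi$ for $\pi_{n\Z}$, which remembers only $\Lambda_0$. For $s\in\Z/n\Z$ we write $q_s$ and $\pi_s$ for the maps which forget the $\Lambda_j$ with $j\equiv s$, so that $q_s$ is a $\mathbb P^1$-bundle.

Let $\Gr^\eta$ be the $G(\C[[z]])$-orbit of $z^\eta$ in the affine Grassmannian and $\Gr^{\leq\eta}$ its closure. We embed $\Gr^{\leq\eta}\times\Spec A$ in $\Fl_{n\Z}$ as a scheme of lattices between $z^{n-1}R[z]^n$ and $R[z]^n$. It carries the $T$-equivariant line bundle $\Lcal:=\det(R[z]^n/\Lambda)$. There is an affine bundle $\Gr^\eta\to G/B$, invariant under the first congruence subgroup and under the automorphisms of $\C[[z]]$, and $\Lcal^{-1}|_{\Gr^\eta}$ is the pull-back of $\Ocal(-\rho)$.

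When $t$ is invertible, a chain amounts to a chain of $R[[v]]$-lattices together with a single $R[[z]]$-lattice. We call a chain of $R[[v]]$-lattices \emph{monomial} if its members have the form $v^\nu R[[v]]^n$ with $\nu\in\Z^n$. Let $\Bcal$ be the zero scheme of $\xi$ in $\Gr^\eta_{\C(t)}$. For a monomial chain $c=(c_j)_{j\in J}$, with $c_j$ of colength $j$, we obtain a copy $\Bcal_c$ of $\Bcal$ in the generic fibre of $Z_J$.

\begin{lem}\label{generic}
(i) The scheme $\Bcal$ is isomorphic to $(G/B)_{\C(t)}$.\\
(ii) The scheme $\pi_J^{-1}(\Bcal_c)$ is the disjoint union of the $\Bcal_{c'}$, for the complete monomial chains $c'$ extending $c$.
\end{lem}
\begin{proof}
Conjugation by $(1+z/t)^a\in T(\C(t)[[z]])$ transforms $\xi$ into $vz\partial_z$, and $v$ is a unit. So $\Bcal$ is isomorphic to the fixed locus of loop rotation on $\Gr^\eta$, which gives (i). The operator $\xi$ acts on $v^\nu R[[v]]^n/v^{\nu}vR[[v]]^n$ diagonally, with the distinct eigenvalues $-t(a_i+\nu_i)$. This gives (ii).
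\end{proof}

For $\mu\in\Z^n$ with $\sum_i\mu_i=0$, let $S_\mu\subset Z_{n\Z}$ be the closure of $\Bcal_c$, where $c_0=v^\mu R[[v]]^n$. We set:
$$S:=S_0\subseteq\Gr^{\leq\eta}\times\Spec A,\qquad \Ycal:=\pi^{-1}(S),\qquad \Ncal_0:=\Lcal^{-1}|_S.$$
Let $(L_j)_{j\in\Z}$ be the periodic chain such that $L_j$ has basis $ve_1,\dots,ve_j,e_{j+1},\dots,e_n$ for $0\leq j\leq n$. We let $M\subset\Ycal$ be the closure of $\Bcal_{(L_j)}$.

\begin{rem}\label{translate}
{\rm Multiplication by $v^\mu$ identifies the ind-schemes $Z_J$ for the parameter $a+\mu$ with those for $a$, and sends $S_0$ to $S_\mu$. As $a+\mu$ satisfies the same hypothesis as $a$, whatever we prove for $S_0$ holds for $S_\mu$. We denote by $\Ncal_\mu$ the $T$-equivariant line bundle on $S_\mu$ obtained from $\Ncal_0$ in this way. The generic fibre of $\Ncal_\mu$ is the equivariant line bundle $\Lcal^{-1}|_{\Bcal}$, independently of $\mu$.}
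\end{rem}

\subsection{The special fibre}

We bound the dimension of $\overline Z_J$ by a standard computation on Schubert cells (compare \cite{GKM}, \cite{LLLM}).

At $t=0$ we have $z=v$, and $\overline{\Fl}_J$ is a connected component of a partial affine flag variety. Let $I\subset G(\C[[v]])$ be the preimage of $B$; its orbits are called \emph{cells}. For $\hbar\in\{0,1\}$ set $\xi_\hbar:=v(\hbar v\partial_v+a)$, so that $\xi_1$ is the reduction of $\xi$. Let $X_\hbar^\circ$ be the zero scheme of $\xi_\hbar$ in $\Gr^\eta$ and $X_\hbar$ its closure.

\begin{lem}\label{dim}
(i) The zero locus of $\xi_\hbar$ in $\overline{\Fl}_J$ has dimension $\leq N$.\\
(ii) The scheme $X_\hbar^\circ$ is smooth and irreducible of dimension $N$. The weights of $T$ on its tangent space at $v^\eta$ are the positive roots.\\
(iii) The zero locus of $\xi_\hbar$ in $\Gr^{\leq\eta}\setminus\Gr^\eta$ has dimension $\leq N-2$.
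\end{lem}
\begin{proof}
The vector field $\xi_\hbar$ is tangent to the cells. Its zero scheme is stable under $T\times\Gbb_m$, where $\Gbb_m$ acts by loop rotation, and a cocharacter of this torus contracts each cell to its monomial point $x$. The tangent space of the cell at $x$ has a basis $v^mE_{ij}$, where $i\neq j$ and $m$ runs through an interval $I_{ij}$, and at most one of $I_{ij}$, $I_{ji}$ is nonempty. The linear part of $\xi_\hbar$ at $x$ is:
$$v^mE_{ij}\longmapsto(\hbar m+a_i-a_j)\,v^{m+1}E_{ij}.$$
The dimension of its kernel is the number of nonempty intervals. This number bounds the dimension of the zero locus in the cell, whence (i).

The same computation, in the tangent space of $\Gr^\eta$ at $v^{w\eta}$ for $w\in S_n$, gives a kernel of dimension $N$, with the stated weights if $w=1$. Since $\xi_\hbar$ is tangent to the fibres of $\Gr^\eta\to G/B$, the scheme $X^\circ_\hbar$ is locally defined by $\dim\Gr^\eta-N$ equations. It is thus smooth of dimension $N$ at the points $v^{w\eta}$. The same then holds everywhere, because any nonempty closed $T\times\Gbb_m$-stable subset of $\Gr^\eta$ contains one of these points.

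For the cell of $v^\nu$ in the affine Grassmannian, $I_{ij}$ and $I_{ji}$ are both empty if $\nu_i=\nu_j$, or if $\nu_i=\nu_j+1$ and $i>j$. So among the cells of $\Gr^\eta$ only that of $v^\eta$ meets $X^\circ_\hbar$ in dimension $N$. This intersection is connected, being contracted to a point, and (ii) follows.

For (iii) it is enough to see that a dominant $\lambda<\eta$ has at least two pairs of equal entries. Otherwise $\lambda=\eta-\omega+\mu$, with $\omega=(1,\dots,1,0,\dots,0)$ (possibly zero) and $\mu$ dominant. Then $\mu<\omega$, which is impossible as $\omega$ is minuscule or zero.
\end{proof}

\subsection{The scheme $S$ is Cohen--Macaulay}

We first treat $X_0$, which is the main component of the fundamental domain of an affine Springer fibre in the sense of \cite{Chen}, and then deform twice. The use of a sign-isotypic part below comes from Arinkin's construction of Poincar\'e sheaves (\cite{Arinkin}).

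\begin{prop}\label{higgs}
The variety $X_0$ is Cohen--Macaulay.
\end{prop}
\begin{proof}
Consider the rings $\tilde\ofrak:=\C[v]^n$ and $\ofrak:=\C[v,av]\subset\tilde\ofrak$. We have $\ofrak\simeq\C[x,y]/(h)$ with $h:=\prod_i(y-a_ix)$. The part of degree $d$ of $\ofrak$ is spanned by the $v^da^j$ with $j\leq d$. Hence $\ofrak$ contains $\cfrak:=v^{n-1}\tilde\ofrak$ and is a point of $\Gr^\eta$. The points of $X_0$ are $\ofrak$-modules between $\cfrak$ and $\tilde\ofrak$.

Set $m:=2N$, and let $\Abb^m$ be the space of $f=(f_1,\dots,f_n)\in\tilde\ofrak$ with each $f_i$ monic of degree $n-1$. It maps isomorphically to $\tilde\ofrak/\cfrak$. Define:
$$\widetilde X:=\{(\Lambda,f)\in X_0\times\Abb^m\mid f\Lambda\subseteq\ofrak\}.$$
The coefficient of $v^{n-2}$ in $\sum_if_ig_i/\prod_{j\neq i}(a_i-a_j)$ is a perfect pairing on $\tilde\ofrak/\cfrak$. By Lagrange interpolation $\ofrak/\cfrak$ is its own orthogonal. As $\Lambda$ is an $\ofrak$-module, the condition $f\Lambda\subseteq\ofrak$ means $f\in\Lambda^\perp$. So $\widetilde X$ is a vector bundle of rank $N$ over $X_0$, and it suffices to show that this integral scheme of dimension $m$ is Cohen--Macaulay.

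Let $H$ be the Hilbert scheme of $m$ points in the plane. The map $(\Lambda,f)\mapsto(\Spec(\ofrak/f\Lambda),f)$ is a proper monomorphism $\widetilde X\to H\times\Abb^m$, hence a closed immersion. Let $U\subset\Abb^m$ be the locus where all $f_i(0)\neq0$. Over $U$ we must have $\Lambda/\cfrak=f^{-1}(\ofrak/\cfrak)$, and this lattice does lie in $X_0^\circ$. Therefore $\widetilde X$ is the closure of the graph $\Gamma$ of the map:
$$U\longrightarrow H,\qquad f\longmapsto\coprod_i\{y=a_ix,\ f_i(x)=0\}.$$

Let $\mathbb I\subset H\times(\Abb^2)^m$ be the isospectral Hilbert scheme, i.e.\ the reduced fibre product over the symmetric power of $\Abb^2$. By the main theorem of \cite{Haiman} it is irreducible and Cohen--Macaulay of dimension $2m$. Label the $m$ points as $p_{ij}=(x_{ij},y_{ij})$ with $1\leq i\leq n$, $1\leq j\leq n-1$, and let $W\subset\mathbb I$ be defined by the $m$ equations $y_{ij}=a_ix_{ij}$. The fibre of the Hilbert--Chow morphism over a cycle with $r$ distinct points has dimension $m-r$ (\cite{Briancon}). Such cycles on the curve $h=0$ form a family of dimension $\leq r$, and of dimension $\leq r-1$ if they contain the origin. So $W$ is Cohen--Macaulay of pure dimension $m$, and the locus where some $x_{ij}$ vanishes has dimension $<m$.

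The formula $f_i:=\prod_j(v-x_{ij})$ defines a finite map $W\to H\times\Abb^m$, invariant under $(S_{n-1})^n$. The sign-isotypic summand of the direct image of $\Ocal_W$ is a Cohen--Macaulay sheaf of dimension $m$. Since $\Ocal_W$ is a quotient of $\Ocal_H[x_{ij}]$, this sheaf is generated by $\Delta:=\prod_i\prod_{j<j'}(x_{ij}-x_{ij'})$. It is thus the structure sheaf of a nonempty Cohen--Macaulay subscheme $V\subset H\times\Abb^m$ of pure dimension $m$, in which the part $V_U$ over $U$ is schematically dense. It remains to prove $V_U\subseteq\Gamma$ as schemes, for then $V_U=\Gamma$ by dimension, and $V=\widetilde X$.

We work on an open subset of $H$ on which polynomials $\phi=(\phi_1,\dots,\phi_m)$ form a basis of the universal quotient algebra. For an $m$-tuple $g$ of polynomials, let $c(g)\in\Ocal_H$ be its determinant in this basis, and let $\delta(g):=\det(g_r(p_{ij}))$. On $\mathbb I$ we have $\delta(g)=c(g)\delta(\phi)$, hence $c(g)\delta(g')=c(g')\delta(g)$ for all $g,g'$. Take for $g$ the tuple $\phi$ with one entry replaced by $h$, so that $\delta(g)=0$ on $W$. Take for $g'$ lifts of the elements $v^{n-1+j}e_i\in\ofrak$, $0\leq j\leq n-2$, so that $\delta(g')=\pm\Delta\prod x_{ij}^{n-1}$ on $W$. We find $c(g)=0$ on $V_U$. In other words, over $V_U$ the universal subscheme lies in the curve $h=0$.

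As it avoids the origin, it is of the form $\coprod_i\{y=a_ix,\ f'_i(x)=0\}$ with $f'_i$ monic of degree $n-1$. Finally, on the open subset of $\mathbb I$ where all $x_{ij}\neq0$, the trace of $g\in\C[x^{\pm1},y]$ on the universal algebra is $\sum g(p_{ij})$. Taking for $g$ lifts of the $v^re_i$, we see that $f_i$ and $f'_i$ have the same power sums on $V_U$. Hence $f'=f$ and $V_U\subseteq\Gamma$.
\end{proof}

\begin{prop}\label{spherical}
The special fibre of $S$ is the integral scheme $X_1$, which is normal and Cohen--Macaulay. In particular $S$ is Cohen--Macaulay, and smooth over $A$ along $X_1^\circ$.
\end{prop}
\begin{proof}
We use Hironaka's lemma (\cite[Lem.III.9.12]{Hartshorne}) in the following form. Suppose that an integral scheme, flat and of finite type over the local ring of $\Abb^1$ at $0$, has an irreducible and generically reduced special fibre, whose reduction is normal. Then this special fibre is reduced. Note also that by Lemma \ref{dim} and Serre's criterion, $X_\hbar$ is normal as soon as it is Cohen--Macaulay.

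Consider first the vector field $v(uv\partial_v+a)$ on $\Gr^\eta$ over $\C[u]_{(u)}$. Its zero scheme is locally defined by $\dim\Gr^\eta-N$ equations and has special fibre $X_0^\circ$, so it is smooth over the base along $X_0^\circ$. Its generic fibre is obtained from $X_1^\circ$, which is defined over $\Q(a)$, by the field extension $\Q(a)\to\C(u)$, $a\mapsto a/u$. Let $\mathcal X$ be the closure of this generic fibre in $\Gr^{\leq\eta}$. The special fibre of $\mathcal X$ has pure dimension $N$ and meets $\Gr^\eta$ in the scheme $X_0^\circ$. By (iii) of Lemma \ref{dim} its reduction is $X_0$. By Proposition \ref{higgs} and Hironaka's lemma it is equal to $X_0$. Hence the projective scheme $\mathcal X$ is Cohen--Macaulay, and so are its generic fibre and $X_1$.

Now apply the same argument to $\xi=z(z+t)\partial_z+za$ over $A$, which is also tangent to the fibres of $\Gr^\eta\to G/B$. The generic fibre is $\Bcal$, its closure is $S$, and we obtain $\overline S=X_1$.
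\end{proof}

\section{Cohen--Macaulay sheaves on the special fibre}\label{sheaves}

We construct a class of Cohen--Macaulay sheaves on the $\overline Z_J$ which contains $\overline\Ncal_0$ and is stable under $\pi_J^*$ and $R\pi_{J*}$. In this section $t=0$ and we omit the bars on $\Fl_J$ and $Z_J$.

\subsection{Reversing galleries}

We compare the logarithmic forms on a Bott--Samelson variety with those on the variety of the reversed word.

Let $\Phi\subset\Fl$ be the locus where $\Lambda_{-N}=\C[v]^n$. It is a copy of $G/B$ on which $\xi$ vanishes. Let $e\in\Phi$ be the point fixed by $I$. A \emph{gallery} of type $(s_1,\dots,s_\ell)$ is a sequence $(x_0,\dots,x_\ell)$ in $\Fl$ with $q_{s_r}(x_{r-1})=q_{s_r}(x_r)$ for all $r$.

Fix a reduced word $(s_1,\dots,s_\ell)$ for an element $w$ of the affine Weyl group. Let $V$ be the variety of galleries of this type with $x_0=e$, let $D$ be the normal crossings divisor $\bigcup_r\{x_{r-1}=x_r\}$ and let $f:=x_\ell$. The map $f$ identifies $V\setminus D$ with the cell of $w$. We define $V'$, $D'$, $f'$ in the same way from the reversed word.

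\begin{lem}\label{reverse}
For all $i,j$ we have:
$$R^jf_*\big(\Omega^i_V(\log D)(-D)\big)=0\Longleftrightarrow R^jf'_*\big(\Omega^{\ell-i}_{V'}(\log D')(-D')\big)=0.$$
\end{lem}
\begin{proof}
Let $P_r\supset I$ be the parahoric subgroup of type $s_r$ and $\mathbb V:=P_1\times^I\dots\times^IP_\ell$. We have $V=\mathbb V/I$ and, by inversion, $V'=I\backslash\mathbb V$. The multiplication map $\mathbb V\to\overline{IwI}$ is a faithfully flat base change of both $f$ and $f'$, and $D$, $D'$ have the same pull-back to $\mathbb V$. Let $\Tcal$ and $\Tcal'$ be the pull-backs of $T_V(-\log D)$ and $T_{V'}(-\log D')$. We will show that they are dual to each other. This implies the lemma: indeed we then have $\wedge^i\Tcal^\vee\simeq\wedge^{\ell-i}\Tcal'^\vee\otimes\det\Tcal'$, and $\omega_{V'}(D')$ is the pull-back of a line bundle by $f'$ (\cite[Prop.8.1.2]{Kumar}).

A point of $\mathbb V$ gives a gallery $(x_0,\dots,x_\ell)$. The bundle $\Tcal$ (resp.\ $\Tcal'$) is that of its logarithmic deformations with $x_0$ (resp.\ $x_\ell$) fixed. Let $\ifrak_r\subset\mathfrak{gl}_n(\C((v)))$ be the Lie algebra of the stabilizer of $x_r$. Working modulo $v^m\mathfrak{gl}_n(\C[[v]])$ for $m\gg0$, we view the $\ifrak_r$ as vector bundles. Let $b_r\in\ifrak_r$ move $x_{r+1},\dots,x_\ell$, and let $b'_u\in\ifrak_u$ move $x_0,\dots,x_{u-1}$. This defines maps:
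$$\bigoplus_{r=0}^{\ell-1}\ifrak_r\longrightarrow\Tcal,\qquad\bigoplus_{u=1}^{\ell}\ifrak_u\longrightarrow\Tcal'.$$
They are surjective, because the vector fields on $\mathbb P^1$ vanishing at $\infty$ generate $T_{\mathbb P^1}(-\infty)$. Away from $D$ both kernels are spanned by the elements $(c,-c)$ placed in positions $(r-1,r)$, where $c\in\ifrak_{r-1}\cap\ifrak_r$, $1\leq r\leq\ell$, and an entry outside the range of the sum is dropped.

Let $(b,b')$ be the constant term of $\tr(bb')$. For $b\in\ifrak_r$ let $\bar b\in\C^{\Z/n\Z}$ be the list of its eigenvalues on the lines $\Lambda_j/\Lambda_{j+1}$ of $x_r$. Let $\sigma_r$ be the transposition of $s_r-1$ and $s_r$. We use two facts. If $b,b'$ lie in the same $\ifrak_r$, then $(b,b')$ is the standard product $\langle\bar b,\bar b'\rangle$. If $x_{r-1}\neq x_r$, the two lists attached to $c\in\ifrak_{r-1}\cap\ifrak_r$ are exchanged by $\sigma_r$. Define:
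$$\beta(b,b'):=\sum_{0\leq r<u\leq\ell}\Big((b_r,b'_u)-\langle\sigma_u\cdots\sigma_{r+1}\bar b_r,\bar b'_u\rangle\Big).$$
Take $b=(c,-c)$ in positions $(r-1,r)$, away from $D$. The terms with $u>r$ cancel in pairs by the second fact, and the term with $u=r$ is zero by both facts. The situation is symmetric in $b$ and $b'$. As $\mathbb V$ is integral and the two kernels are subbundles, $\beta$ descends to a pairing of $\Tcal$ with $\Tcal'$ on all of $\mathbb V$.

It remains to see that it is perfect at each point. Since $\beta(\ifrak_{r-1},\ifrak_u)=0$ for $u<r$, it is enough that $\beta(\ifrak_{r-1},\ifrak_r)\neq0$ for all $r$: we then get a triangular $\ell\times\ell$ matrix of values with nonzero diagonal. If $x_{r-1}=x_r$, this pairing is $\langle\bar b-\sigma_r\bar b,\bar b'\rangle$, which is not identically zero. If $x_{r-1}\neq x_r$, take for $b$ and $b'$ opposite root vectors in the Levi factor of the parahoric subalgebra of $q_{s_r}(x_r)$.
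\end{proof}

\subsection{A vanishing theorem}

We bound the higher direct images of twisted relative differential forms.

Given $J_1,\dots,J_r$ as in \S\ref{prelim}, we call \emph{tower} the smooth projective variety:
$$Y:=\{(x_0,\dots,x_r)\in\Phi\times\Fl^r\mid q_{J_u}(x_{u-1})=q_{J_u}(x_u)\text{ for }1\leq u\leq r\}.$$
It is smooth over $\Phi$ via $x_0$, and we pull back $\Ocal(-\rho)$ by this map. We set $f:=x_r$ and $f_J:=q_J\circ f$. We write $Y_J:=Y\times_{\Fl_J}\Fl$ for the tower obtained by appending $J$.

We use the following part of Saito's theory (\cite[\S2.3]{Saito1}, \cite[\S\S3, 4]{Saito2}). For a complex variety $V$ and $i\in\Z$, the graded de Rham complex gives a triangulated functor $\gr_i:=\mathrm{Gr}^F_{-i}\mathrm{DR}(-)[i]$ from $D^b\mathrm{MHM}(V)$ to $D^b_{\rm coh}(V)$ such that:
\begin{enumerate}
\item[(a)] it commutes with proper direct images, and $\gr_i(\mathcal M(-d)[-2d])=\gr_{i-d}(\mathcal M)[-d]$;
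\item[(b)] it sends a mixed Hodge module into $D^{\leq-i}$;
\item[(c)] if $V$ is smooth and $\jmath$ is the inclusion of the complement of a simple normal crossings divisor $D$, then $\gr_i(\jmath_!\Q^H)=\Omega^i_V(\log D)(-D)$.
\end{enumerate}

\begin{theo}\label{vanishing}
For every tower $Y$ and all $J$, $i$ we have $Rf_{J*}(\Omega^i_{Y/\Phi}\otimes\Ocal(-\rho))\in D^{\leq i}$.
\end{theo}
\begin{proof}
Locally on $\Fl_J$ the tower $Y_J$ is the product of $Y$ with a fibre of $q_J$. So the complex for $(Y_J,\Z)$ locally contains the pull-back of the complex for $(Y,J)$ as a direct summand, and we may assume $J=\Z$.

\noindent{\bf Step 1.} Let $\jmath_C:C\hookrightarrow\Fl$ be the cell of an element $w$ of length $\ell$, and $C'$ the cell of $w^{-1}$. As $C'$ is smooth and affine, $\jmath_{C'!}\Q^H[\ell]$ is a mixed Hodge module. Thus $\gr_{\ell-i}(\jmath_{C'!}\Q^H)\in D^{\leq i}$ by (b). By (a), (c) and Lemma \ref{reverse} we deduce $\gr_i(\jmath_{C!}\Q^H)\in D^{\leq i}$ for all $i$.

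Let $\mathbf T_J$ be the class of iterated extensions of objects $\jmath_{C!}\Q^H(-d)[-2d]$, for $C$ a cell of $\Fl_J$ and $d\geq0$. The preimage under $q_J$ of a cell is a union of cells, each of which is a trivial affine bundle over it. Hence $q_{J*}\mathbf T_\Z\subseteq\mathbf T_J$ and $q_J^*\mathbf T_J\subseteq\mathbf T_\Z$, for the derived functors on Hodge modules. By (a) and the above, $\gr_i(\mathbf T_\Z)\subseteq D^{\leq i}$.

\noindent{\bf Step 2.} Fix a reduced word, of length $N$, for the longest element of the Weyl group of $\Phi$. For $0\leq l\leq N$ let $Y^l$ classify a point of $Y$ together with a gallery $(x_{-l},\dots,x_0)$ in $\Phi$ whose type is given by the last $l$ letters. Let $D^l$ be the divisor where two consecutive members of this gallery coincide. View $Y^l$ over $\Phi$ via $x_{-l}$, and set:
$$\Gcal_l:=\Omega^i_{Y^l/\Phi}(\log D^l)(-D^l)\otimes x_{-l}^*\Ocal(-\rho).$$
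The map $g:Y^{l+1}\to Y^l$ is a $\mathbb P^1$-bundle with the section $E:=\{x_{-l-1}=x_{-l}\}$, and $D^{l+1}=g^*D^l+E$. There is a line bundle $\omega$ on $Y^l$ and an exact sequence:
$$0\longrightarrow(g^*\omega)(E)\longrightarrow\Omega^1_{Y^{l+1}/\Phi}(\log D^{l+1})\longrightarrow g^*\Omega^1_{Y^l/\Phi}(\log D^l)\longrightarrow0.$$
Put $\mathcal E:=x_{-l-1}^*\Ocal(-\rho)$, which has degree $-1$ on the fibres of $g$. Then $\Gcal_{l+1}$ has a subbundle of the form $g^*(-)\otimes\mathcal E$, with quotient $g^*(\Omega^i_{Y^l/\Phi}(\log D^l)(-D^l))\otimes\mathcal E(-E)$. We have $Rg_*\mathcal E=0$, and so $Rg_*\mathcal E(-E)=x_{-l}^*\Ocal(-\rho)[-1]$. Hence $Rg_*\Gcal_{l+1}=\Gcal_l[-1]$, and by induction:
\begin{equation}\label{shift}
R(x_r)_*\Gcal_N=Rf_*\Gcal_0[-N].
\end{equation}

\noindent{\bf Step 3.} Let $Y_e$ be the fibre of $Y^N$ over $e$, and $\jmath$ the inclusion of the complement of $D^N$ in $Y_e$. This complement is the part of $Y$ where $x_0$ lies in the open cell $C$ of $\Phi$. By proper base change $(x_r)_*\jmath_!\Q^H$ is obtained from $\jmath_{C!}\Q^H$ by applying the functors $q_{J_u}^*q_{J_u*}$ successively, so it belongs to $\mathbf T_\Z$. By Step 1, (a) and (c), the direct image of $\Gcal_N|_{Y_e}$ on $\Fl$ lies in $D^{\leq i}$.

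The map $(x_{-N},x_r):Y^N\to\Phi\times\Fl$ is $G$-equivariant, so locally on $\Phi$ it is a product of the identity with $Y_e\to\Fl$. The direct image of $\Gcal_N$ on $\Phi\times\Fl$ therefore lies in $D^{\leq i}$. As $\dim\Phi=N$, the left hand side of (\ref{shift}) lies in $D^{\leq i+N}$, which proves the theorem.
\end{proof}

\subsection{Koszul complexes}

We apply Theorem \ref{vanishing} to the Koszul complex of a vector field, as in \cite{CL}.

The vector field $\xi$ acts diagonally on a tower $Y$, and is tangent to the fibres of $Y\to\Phi$. Let $K(Y)$ be the complex with $\Omega^i_{Y/\Phi}\otimes\Ocal(-\rho)$ in degree $-i$, whose differential is the contraction with $\xi$. Set $\Kcal_J(Y):=Rf_{J*}K(Y)$ and $\Kcal(Y):=\Kcal_\Z(Y)$.

\begin{prop}\label{koszul}
(i) The complex $\Kcal_J(Y)$ is a coherent sheaf on $Z_J$ placed in degree $0$. It is zero or Cohen--Macaulay of pure dimension $N$, and it is isomorphic to its dual.\\
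(ii) We have $R\pi_{J*}\Kcal(Y)=\Kcal_J(Y)$ and $\pi_J^*\Kcal_J(Y)\simeq\Kcal(Y_J)$.
\end{prop}
\begin{proof}
Locally on the image of $f_J$, the ideal of $Z_J$ is generated by the $\xi(g)$ for local functions $g$. Multiplication by $\xi(g)$ on $K(Y)$ is homotopic to zero, via the exterior product with $dg$. So the cohomology sheaves of $\Kcal_J(Y)$ are sheaves on $Z_J$, and have dimension $\leq N$ by Lemma \ref{dim}.

Theorem \ref{vanishing} gives $\Kcal_J(Y)\in D^{\leq0}$. By the bound on dimensions, its Grothendieck dual lies in $D^{\geq-N}$. On the other hand $\omega_\Phi=\Ocal(-2\rho)$, so the self-duality of Koszul complexes gives $R\mathcal Hom(K(Y),\omega_Y[\dim Y])\simeq K(Y)[N]$. As $f_J$ is proper, the dual of $\Kcal_J(Y)$ is $\Kcal_J(Y)[N]$. Hence $\Kcal_J(Y)$ is concentrated in degree $0$ and its dual in degree $-N$, which is (i).

The first formula of (ii) is clear. For the second, let $g:Y_J\to Y$ be the projection. The inclusion $g^*K(Y)\subseteq K(Y_J)$ and flat base change give a map $q_J^*\Kcal_J(Y)\to\Kcal(Y_J)$. Choose local \'etale coordinates $u_1,\dots,u_d$ for $q_J$. Then $K(Y_J)$ is the tensor product of $g^*K(Y)$ with the Koszul complex of the functions $\xi(u_1),\dots,\xi(u_d)$, which come from $\Fl$. So our map identifies $\Kcal(Y_J)$ with the quotient of $q_J^*\Kcal_J(Y)$ by these functions. They are the equations of $Z$ in $q_J^{-1}(Z_J)$.
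\end{proof}

\begin{prop}\label{start}
There is a tower $Y$ with $\overline\Ncal_0\simeq\Kcal_{n\Z}(Y)$. In particular $S$ is Gorenstein.
\end{prop}
\begin{proof}
Let $C$ be the cell which is closed in $\Gr^\eta$, i.e.\ the fibre of $\Gr^\eta\to G/B$ over the base point. Choose a cell of $\Fl$ mapping isomorphically onto $C$, and a reduced word for it. The associated tower is $Y=G\times^BV$, where $V$ is the Bott--Samelson variety. The divisor $D\subset V$ maps into $\overline C\setminus C$, which does not meet $\Gr^\eta$. Hence $f_{n\Z}$ maps $Y$ to $\Gr^{\leq\eta}$ and is an isomorphism over $\Gr^\eta=G\times^BC$.

By (ii) of Lemma \ref{dim}, the complex $K(Y)$ restricts on $\Gr^\eta$ to a resolution of $\Lcal^{-1}|_{X_1^\circ}$. So $\Kcal_{n\Z}(Y)$ and $\overline\Ncal_0$ agree outside a closed subset of dimension $\leq N-2$. Both are Cohen--Macaulay of dimension $N$, by Propositions \ref{koszul} and \ref{spherical}, so they are isomorphic. The self-duality of $\overline\Ncal_0$ shows that the dualizing sheaf of $\overline S$ is $\Lcal^{-2}$.
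\end{proof}

\section{The local model is Cohen--Macaulay}\label{model}

We return to the ind-schemes $Z_J$ over $A$ and prove Theorem \ref{3}.

\subsection{Wall-crossing functors}

We define a class of sheaves on $Z$ and compute their direct images under $\pi$.

For a coherent sheaf $\Fcal$ on $Z_J$ set $\D\Fcal:=R\mathcal Hom(\Fcal,\omega^\bullet)[-N]$, where $\omega^\bullet$ is the dualizing complex relative to $A$ of a projective subscheme carrying $\Fcal$. By Lemma \ref{dim} the support of $\Fcal$ has dimension $\leq N+1$, so $\D\Fcal\in D^{\geq0}$. We say that $\Fcal$ is \emph{maximal Cohen--Macaulay} (MCM) if $\D\Fcal$ is concentrated in degree $0$. Equivalently, $\Fcal$ is flat over $A$ and $\overline\Fcal$ is zero or Cohen--Macaulay of pure dimension $N$. The functor $\D$ is a duality on MCM sheaves, and commutes with $R\pi_{J*}$.

If $\Hcal$ is MCM on $Z_J$ then, since $\dim\overline Z\leq N$, the element $t$ and the local equations of $Z$ in $q_J^{-1}(Z_J)$ form a regular sequence on $q_J^*\Hcal$. So $\pi_J^*\Hcal$ is MCM and is resolved by the Koszul complex $q_J^*\Hcal\otimes\Omega^\bullet_{q_J}$. Dualizing this complex gives a functorial isomorphism $\D\pi_J^*\Hcal\simeq\pi_J^*\D\Hcal$. For $\pi_s$ the resolution reads:
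\begin{equation}\label{twoterm}
0\longrightarrow q_s^*\Hcal\otimes\Omega^1_{q_s}\longrightarrow q_s^*\Hcal\longrightarrow\pi_s^*\Hcal\longrightarrow0.
\end{equation}

For $s\in\Z/n\Z$ set $\Theta_s:=\pi_s^*\pi_{s*}$. For a word $y=(s_1,\dots,s_l)$, possibly empty, set $\Theta_y:=\Theta_{s_l}\cdots\Theta_{s_1}$, and let $y'$ be the reversed word. Let $\mathbf P$ be the class of finite direct sums of sheaves $\Theta_y\pi^*\Ncal_\mu$. These sheaves are $T$-equivariant. By Lemma \ref{generic} and Remark \ref{translate}, their generic fibres are direct sums of copies of the equivariant line bundle $\Lcal^{-1}|_\Bcal$ placed on various $\Bcal_c$.

\begin{prop}\label{good}
Let $\Pcal,\Qcal\in\mathbf P$.\\
(i) The sheaves $\Pcal$ and $\D\Pcal$ are MCM and $\pi_{J*}$-acyclic for all $J$, and $\pi_{J*}\Pcal$ is MCM.\\
(ii) We have functorial isomorphisms $\pi_*\Theta_y\D\Pcal\simeq\D\pi_*\Theta_y\Pcal$ and $\Theta_y\D\Pcal\simeq\D\Theta_y\Pcal$.\\
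(iii) We have a functorial isomorphism $\Hom(\Theta_{y'}\Qcal,\Pcal)\simeq\Hom(\Qcal,\Theta_y\Pcal)$.\\
(iv) Every morphism $\Qcal\to\Pcal$ is $T$-equivariant.
\end{prop}
\begin{proof}
For (i) we may assume $\Pcal=\Theta_y\pi^*\Ncal_0$ by Remark \ref{translate}. We show by induction on the length of $y$ that $\Pcal$ is MCM and that $\overline\Pcal\simeq\Kcal(Y)$ for some tower $Y$. For the empty word this follows from Propositions \ref{start} and \ref{koszul}. If it holds for $\Pcal$, then $R\pi_{J*}\Pcal\otimes^L_A\C=\Kcal_J(Y)$ is concentrated in degree $0$. By Nakayama's lemma and properness, $R\pi_{J*}\Pcal$ is an $A$-flat sheaf with reduction $\Kcal_J(Y)$, hence is MCM. So $\pi_J^*\pi_{J*}\Pcal$ is MCM with reduction $\Kcal(Y_J)$, which completes the induction. The assertions on $\D\Pcal$, and (ii), follow because $\D$ commutes with $R\pi_{J*}$ and with $\pi_J^*$.

For (iii) it is enough to treat one letter $s$. Then:
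$$\Hom(\Qcal,\Theta_s\Pcal)\simeq\Hom(\Theta_s\D\Pcal,\D\Qcal)\simeq\Hom(\pi_{s*}\D\Pcal,\pi_{s*}\D\Qcal)\simeq\Hom(\pi_{s*}\Qcal,\pi_{s*}\Pcal),$$
and the last module is $\Hom(\Theta_s\Qcal,\Pcal)$. By flatness (iv) can be checked on the generic fibre, where a morphism is a matrix of scalars.
\end{proof}

\begin{prop}\label{split}
For $\Pcal\in\mathbf P$ the sheaf $\pi_*\Pcal$ is a finite direct sum of sheaves $\Ncal_\mu$.
\end{prop}
\begin{proof}
The sheaf $\pi_*\Pcal$ is flat over $A$, so it is a sheaf on the reduced union of finitely many $S_\mu$. The generic fibres of the $S_\mu$ are disjoint. Their special fibres are irreducible by Proposition \ref{spherical}. They are also pairwise distinct, since $v^{\mu+\eta}$ lies in $\overline S_\mu$, and lies in $\overline S_{\mu'}\subseteq v^{\mu'}\Gr^{\leq\eta}$ only if $\mu\leq\mu'$. So the $S_\mu$ meet in codimension $\geq2$. Endomorphisms of an MCM sheaf extend uniquely across such a locus. Hence $\pi_*\Pcal=\bigoplus_\mu\Fcal_\mu$ with $\Fcal_\mu$ an equivariant MCM sheaf on $S_\mu$.

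By Remark \ref{translate} it is enough to treat $\mu=0$. The sheaf $\Gcal:=\Fcal_0\otimes\Ncal_0^{-1}$ is MCM on $S$, and its generic fibre is $\Ocal_\Bcal^m$ for some $m$, with the trivial linearization. So $\Gamma:=H^0(S,\Gcal)$ is free of rank $m$ over $A$, it consists of invariant sections, and $\Gamma/t\Gamma$ injects into $H^0(\overline S,\overline\Gcal)$.

Let $x:=v^\eta\in X_1^\circ$. As $S$ is regular at $x$, the sheaf $\Gcal$ is free near $x$. The point $x$ lies on the $T$-fixed section $z^\eta$ of $S$, so $T$ acts trivially on the fibre $\Gcal(x)$. By (ii) of Lemma \ref{dim} there are no nonzero invariants in $\mathrm{Sym}^d(T_x^*\overline S)\otimes\Gcal(x)$ for $d>0$. An invariant section of $\overline\Gcal$ which vanishes at $x$ therefore vanishes near $x$, and then everywhere, as $\overline\Gcal$ is torsion free on the integral scheme $\overline S$. So $\Gamma/t\Gamma\to\Gcal(x)$ is injective, hence bijective.

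The evaluation map $\Gamma\otimes_A\Ocal_S\to\Gcal$ is thus an isomorphism near $x$ and on the generic fibre. As $\overline S$ is irreducible, it is an isomorphism in codimension $1$. Both sheaves being MCM, it is an isomorphism.
\end{proof}

The module $\Hom(\Ncal_\mu,\Ncal_{\mu'})$ is $A$ if $\mu=\mu'$ and $0$ otherwise. Set $\Qcal_{y,\mu}:=\Theta_{y'}\pi^*\Ncal_\mu$. Proposition \ref{split} and (iii) of Proposition \ref{good} give an isomorphism, functorial in $\Pcal\in\mathbf P$:
\begin{equation}\label{mult}
\pi_*\Theta_y\Pcal\simeq\bigoplus_\mu\Hom(\Qcal_{y,\mu},\Pcal)\otimes_A\Ncal_\mu.
\end{equation}
The $A$-modules on the right are free of finite rank, and almost all zero.

\subsection{A criterion for exactness}

We show that finitely many of the functors $\pi_*\Theta_y$ detect exactness. The fact that an affine Springer fibre is connected by chains of lines, used in the next lemma, goes back to \cite{KL}.

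\begin{lem}\label{gallery}
There is an integer $\ell_0$ with the following property. Every $T$-fixed point $x_0\in\overline Z(\C)$ is the start of a gallery $(x_0,\dots,x_l)$ contained in $\overline Z(\C)$, with $l\leq\ell_0$, such that the fibre of $\pi$ through $x_l$ has only one point.
\end{lem}
\begin{proof}
The chain $x_0$ is monomial. Write $\pi(x_0)=v^{\mu+\eta}\C[[v]]^n$ and set $b:=a+\mu$, $u:=(v^{\mu_1},\dots,v^{\mu_n})$. The $i$-th entry of $\xi^ju$ is $b_i(b_i+1)\cdots(b_i+j-1)v^{\mu_i+j}$. As the $b_i$ are distinct, $u,\xi u,\dots,\xi^{n-1}u$ is a basis of a lattice $\Lambda\in v^\mu\Gr^\eta$, and $\xi^nu\in v\Lambda$. So $\Lambda$ is $\xi$-stable and $\xi$ acts on $\Lambda/v\Lambda$ as a regular nilpotent endomorphism. Hence there is exactly one point $x\in\overline Z(\C)$ above $\Lambda$.

The lattice $\Lambda$ lies between $v^{n-1}\pi(x_0)$ and $v^{1-n}\pi(x_0)$. So the length of the relative position of $x_0$ and $x$ is bounded by an integer $\ell_0$ depending only on $n$. Given a reduced word for this relative position, there is a unique gallery of that type from $x_0$ to $x$. The automorphisms $\exp(c\xi)$, $c\in\C$, preserve types of galleries and fix $x_0$ and $x$. They therefore fix each member of the gallery, which thus lies in $\overline Z$.
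\end{proof}

\begin{prop}\label{detect}
Let $\Pcal^\bullet=(\Pcal^{-1}\to\Pcal^0\to\Pcal^1)$ be a complex with terms in $\mathbf P$, or the dual of such a complex. If $H^0(\pi_*\Theta_y\Pcal^\bullet)=0$ for all words $y$ of length $\leq\ell_0$, then $H^0(\Pcal^\bullet)=0$.
\end{prop}
\begin{proof}
By Proposition \ref{good} the class of complexes in the statement is stable under the $\Theta_s$. Let $x,x'\in\overline Z(\C)$ be points with $\pi_s(x)=\pi_s(x')$, and assume that $x$ is in the support of $H^0(\Pcal^\bullet)$. We claim that $x'$ is in the support of $H^0(\Pcal^\bullet)$ or in that of $H^0(\Theta_s\Pcal^\bullet)$.

Suppose that the first alternative fails. The support of $H^0(\Pcal^\bullet)$ then meets the line $q_s^{-1}(\pi_s(x))$ in a finite nonempty set. It is therefore finite over a neighbourhood of $\pi_s(x)$, and $\pi_{s*}H^0(\Pcal^\bullet)$ is nonzero at $\pi_s(x)$. The terms of $\Pcal^\bullet$ are $\pi_{s*}$-acyclic and $R^j\pi_{s*}=0$ for $j\geq2$. By the hypercohomology spectral sequence, $\Hcal:=H^0(\pi_{s*}\Pcal^\bullet)$ surjects onto $\pi_{s*}H^0(\Pcal^\bullet)$. So $\Hcal$ is nonzero at $\pi_s(x)$, and $\pi_s^*\Hcal$ is nonzero at $x'$. Now apply (\ref{twoterm}) to the terms of $\pi_{s*}\Pcal^\bullet$. As $q_s$ is flat, we get an exact sequence:
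$$q_s^*\Hcal\otimes\Omega^1_{q_s}\longrightarrow q_s^*\Hcal\longrightarrow H^0(\Theta_s\Pcal^\bullet).$$
The cokernel $\pi_s^*\Hcal$ of the first map embeds in $H^0(\Theta_s\Pcal^\bullet)$, which proves the claim.

Assume now $H^0(\Pcal^\bullet)\neq0$. Its support is projective over $A$, and $T$-stable by (iv) of Proposition \ref{good}. So it contains a $T$-fixed point $x_0$ of the special fibre. Apply the claim successively along the gallery of Lemma \ref{gallery}. We find a word $y$ of length $\leq\ell_0$ such that $H^0(\Theta_y\Pcal^\bullet)$ is nonzero at $x_l$. Over a neighbourhood of $\pi(x_l)$ the map $\pi$ is finite, so $\pi_*$ is exact and faithful there. Hence $H^0(\pi_*\Theta_y\Pcal^\bullet)\neq0$.
\end{proof}

\subsection{Resolutions}

We can now resolve the components of $\Ycal$ by sheaves in $\mathbf P$.

\begin{theo}\label{main}
The scheme $\Ycal$ is flat over $A$, reduced and Gorenstein, and it has $n!$ irreducible components. Every reduced union $\Ycal'$ of irreducible components of $\Ycal$ is Cohen--Macaulay. In particular $M$ and $\overline M$ are Cohen--Macaulay.
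\end{theo}
\begin{proof}
The sheaf $\Pcal_0:=\pi^*\Ncal_0$ is a line bundle on $\Ycal$ and is MCM, so $\Ycal$ is flat. By Lemma \ref{generic} its generic fibre is a disjoint union of $n!$ flag varieties, so $\Ycal$ is reduced with $n!$ components. It is defined by a regular sequence in a smooth $S$-scheme, so it is Gorenstein by Proposition \ref{start}.

Let $\Fcal:=\Pcal_0|_{\Ycal'}$, which is flat over $A$, and $\mathcal I_0:=\ker(\Pcal_0\to\Fcal)$. Define by induction:
$$\Pcal_{i+1}:=\bigoplus_{y,\mu}\Hom(\Qcal_{y,\mu},\mathcal I_i)\otimes_A\Qcal_{y,\mu},\qquad\mathcal I_{i+1}:=\ker(\Pcal_{i+1}\to\mathcal I_i\subseteq\Pcal_i),$$
where $y$ runs through the words of length $\leq\ell_0$ and the map is evaluation. By (\ref{mult}) the sum is finite and $\Pcal_{i+1}\in\mathbf P$. We obtain a complex $\Pcal_\bullet$.

Let $y$ have length $\leq\ell_0$. By construction the complex of free $A$-modules $\Hom(\Qcal_{y,\mu},\Pcal_\bullet)$ has no homology in degrees $>0$. Its homology in degree $0$ embeds in $\Hom(\Qcal_{y,\mu},\Fcal)$, hence is free. So this complex is homotopy equivalent to a free module in degree $0$. By (\ref{mult}), the complex $\pi_*\Theta_y\Pcal_\bullet$ is homotopy equivalent to an MCM sheaf in degree $0$. The same is then true of its dual $\pi_*\Theta_y\D\Pcal_\bullet$.

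By Proposition \ref{detect}, both $\Pcal_\bullet$ and $\D\Pcal_\bullet$ are exact outside degree $0$. Thus $\Pcal_\bullet$ is a resolution of $\Fcal':=H_0(\Pcal_\bullet)$ by MCM sheaves, and for $i>0$ we have:
$$H^i(\D\Fcal')=H^i(\D\Pcal_\bullet)=0.$$
So $\Fcal'$ is MCM, and in particular flat over $A$.

Finally $\mathcal I_0[1/t]$ is a direct summand of $\Pcal_0[1/t]$. A multiple of the projector by a power of $t$ is a morphism from $\Pcal_0=\Qcal_{\emptyset,0}$ to $\mathcal I_0$. Hence $\Pcal_1\to\mathcal I_0$ becomes surjective after inverting $t$. The surjection $\Fcal'\to\Fcal$ is then an isomorphism after inverting $t$, and so an isomorphism by flatness of $\Fcal'$. As $\Fcal$ is a line bundle on $\Ycal'$, the theorem follows.
\end{proof}

\section{Applications to Galois deformation rings}

We pass to mixed characteristic and deduce the results on local and global deformation rings.

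\subsection{Local applications}

We spread out Theorem \ref{main} and combine it with the local model theorem of \cite{LLLM}.

We first recall the definition of $M(\eta,\nabla_{\bf a})$ for ${\bf a}\in\Ocal^n$, taking $t=-p$. Let $L^+\Gcal(R)\subset\GL_n(R[[z]])$ be the group of matrices which are upper triangular modulo $v$, and $\Gr_\Gcal=L^+\Gcal\backslash L\Gcal$ the associated affine Grassmannian over $\Ocal$. Then $M(\eta,\nabla_{\bf a})$ is the closure in $\Gr_\Gcal$ of the locus, in the orbit of $z^\eta$ in the generic fibre, where:
\begin{equation}\label{nabla}
v\frac{dg}{dv}g^{-1}+g\,{\bf a}\,g^{-1}\in\frac1z\Lie L^+\Gcal.
\end{equation}
Acting on row vectors, $L^+\Gcal$ is the stabilizer of the chain $(L_j)$, and $g\mapsto(L_jg)$ embeds $\Gr_\Gcal$ as a closed subfunctor of the functor of periodic chains of lattices. For a row vector $u$ we have $(v\partial_v+{\bf a})(ug)=\big(v\partial_vu+u(v\frac{dg}{dv}g^{-1}+g{\bf a}g^{-1})\big)g$. So (\ref{nabla}) says precisely that all the $L_jg$ are stable under $z(v\partial_v+{\bf a})$.

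\begin{theo}\label{mixed}
There is a nonzero $P_1\in\Z[X_1,\dots,X_n]$, depending only on $n$, such that $M(\eta,\nabla_{\bf a})$ and its special fibre are Cohen--Macaulay whenever $P_1({\bf a})\in\Ocal^\times$.
\end{theo}
\begin{proof}
Let $R_0:=\Z[X_1,\dots,X_n][1/P_1]$, where $P_1\neq0$ will be enlarged twice. Over $R_0[t]$ consider the projective scheme of periodic chains $(\Lambda_j)$ with $z^{n-1}L_j\subseteq\Lambda_j\subseteq L_j$ and $L_j/\Lambda_j$ locally free of rank $N$. Over $R_0[t^{\pm1}]$, let $\mathbb B$ be the subscheme of chains which are stable under $z(v\partial_v+X)$ and such that $\Lambda_0\in\Gr^\eta$. The substitution $v\mapsto tv$ shows that $\mathbb B$ is pulled back from its fibre at $t=1$. By Lemma \ref{generic} we may thus assume that $\mathbb B$ is smooth and proper over $R_0[t^{\pm1}]$.

Let $\mathbb M$ be the schematic closure of $\mathbb B$ over $R_0[t]$, on which $t$ is a nonzerodivisor. The map $R_0[t]\to A$, $X\mapsto a$, is flat, so the base change of $\mathbb M$ to $A$ is $M$. By Theorem \ref{main} the generic fibre of the projective $R_0$-scheme $\overline{\mathbb M}$ is Cohen--Macaulay. By generic flatness and \cite[Th.12.2.1]{EGA} we may assume that $\overline{\mathbb M}$ is flat over $R_0$ with Cohen--Macaulay fibres. By the local criterion of flatness $\mathbb M$ is flat over $R_0[t]$ along $t=0$, hence everywhere.

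If $P_1({\bf a})$ is a unit, we can base change $\mathbb M$ to $\Ocal$ by $X\mapsto{\bf a}$, $t\mapsto-p$. The result is projective and flat over $\Ocal$ and has the same generic fibre as $M(\eta,\nabla_{\bf a})$, so the two are equal. Its special fibre is a base change of a fibre of $\overline{\mathbb M}$, hence is Cohen--Macaulay.
\end{proof}

To a tame type $\tau$ with lowest alcove presentation $(s_j,\mu_j)_j$ are attached in \cite[\S7.3]{LLLM} elements ${\bf a}_{\tau,j}\in\Ocal^n$, with ${\bf a}_{\tau,j}$ congruent modulo $p$ to a permutation of $\mu_j+\eta$. We use \cite[Th.7.3.2]{LLLM} for the weight $\eta$. It provides a nonzero polynomial $P_2$, depending only on $n$, with the following property. If $\tau$ is $P_2$-generic, then Zariski locally the potentially crystalline Emerton--Gee stack of type $(\eta,\tau)$ and the $p$-adic completion of:
$$M_\tau:=\prod_jM(\eta,\nabla_{{\bf a}_{\tau,j}})$$
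admit a common torsor under a torus. The nonzero $R^{\eta,\tau}_{\rhobar}$ are versal rings of this stack. So for each of them there is a complete noetherian local ring which is formally smooth both over $R^{\eta,\tau}_{\rhobar}$ and over the completed local ring of $M_\tau$ at a closed point.

\begin{theo}\label{galois}
Let $P:=P_2(X)\prod_{w\in S_n}P_1(w(X+\eta))$. If $\tau$ is $P$-generic, then for every $\rhobar:G_K\to\GL_n(\F)$ the ring $R^{\eta,\tau}_{\rhobar}$ is zero or Cohen--Macaulay.
\end{theo}
\begin{proof}
All the $P_1({\bf a}_{\tau,j})$ are units. By Theorem \ref{mixed} the scheme $M_\tau$ is flat over $\Ocal$ with Cohen--Macaulay special fibre, hence is Cohen--Macaulay. This property is preserved by completion, and it ascends and descends along formally smooth local morphisms.
\end{proof}

\begin{rem}
{\rm The theorem remains true over the ring of integers $\Ocal'$ of any finite extension of $\Ocal[1/p]$, as the deformation ring is then $R^{\eta,\tau}_{\rhobar}\otimes_\Ocal\Ocal'$. It shows that $R^{\eta,\tau}_{\rhobar}/p$ has no embedded primes. In particular this ring is reduced as soon as its cycle, which is the subject of the Breuil--M\'ezard conjecture, is multiplicity free.}
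\end{rem}

\subsection{Global applications}

We record the consequence for global deformation rings. The argument is the one used in \cite{Snowden} and \cite{HP} for $n=2$.

We use the setting of \cite[\S2]{CHT} and assume $p>n$. Let $F$ be a CM field in which $p$ is unramified, $F^+$ its maximal totally real subfield, and $\Sigma$ a finite set of finite places of $F^+$ which split in $F$, containing the places above $p$. Let $\overline r:G_{F^+}\to\Gcal_n(\F)$ be unramified outside $\Sigma$, where $\Gcal_n$ is the group of {\it loc.cit.}, with $G_F$ the preimage of the neutral component. Assume that $\overline r|_{G_F}$ is absolutely irreducible and that $H^0(G_{F^+},\ad\overline r(1))=0$. Fix a totally odd lift of the multiplier of $\overline r$. For each $u\in\Sigma$ choose a place of $F$ above $u$, and for $u\mid p$ a $P$-generic tame type $\tau_u$ at this place. Let $R$ be the universal ring for deformations of $\overline r$ with this multiplier which are unramified outside $\Sigma$ and potentially crystalline of type $(\eta,\tau_u)$ for $u\mid p$.

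\begin{cor}\label{global}
If $R$ is finite over $\Ocal$, then it is free over $\Ocal$. In that case any surjection from $R$ onto a Hecke algebra which is an isomorphism after inverting $p$ is an isomorphism.
\end{cor}
\begin{proof}
We may assume $R\neq0$. Set $d:=[F^+:\Q]N$ and $m:=n^2|\Sigma|$, and let $R^{\rm loc}$ be the completed tensor product of the local framed deformation rings. The factors at $u\nmid p$ are flat complete intersections of relative dimension $n^2$ (\cite[Th.2.5]{Shotton}). By Theorem \ref{galois} and the dimension formula of \cite{Kisin}, the ring $R^{\rm loc}$ is Cohen--Macaulay of dimension $1+m+d$. The obstruction theory and the Euler characteristic formula of \cite[\S\S2.2, 2.3]{CHT} give, for some $g$, a presentation:
$$R[[x_1,\dots,x_m]]\simeq R^{\rm loc}[[y_1,\dots,y_g]]/(f_1,\dots,f_{g+d}).$$
If $R$ is finite over $\Ocal$, the quotient of this ring by $p$ has dimension $m$. Hence $f_1,\dots,f_{g+d},p$ is part of a system of parameters in a Cohen--Macaulay ring, and so is a regular sequence. Thus $p$ is a nonzerodivisor in $R$.
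\end{proof}

\end{document}
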